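\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\HH{\mathcal H}
\def\Om{\Omega}
\def\pa{\partial}
\def\e{\varepsilon}
\def\s{\sigma}
\def\ka{\kappa}
\newcommand{\cc}{\subset\subset}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The honeycomb theorem for Cheeger $N$-clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Caroccia's honeycomb conjecture for the $N$-Cheeger constant. For every bounded open set $\Om\subset\R^2$, the least sum of the Cheeger constants of $N$ disjoint subsets of $\Om$ is asymptotic to $(\sqrt\pi+\sqrt[4]{12})N^{3/2}/\sqrt{|\Om|}$. No restriction is placed on the shapes or the sizes of the chambers, and the result extends to every power mean of exponent at least $-1$. On each Lipschitz set the remainder is positive and comparable to $NP(\Om)/|\Om|$, with universal constants, and all but $O(\sqrt N)$ chambers of a Cheeger $N$-cluster are close to the Cheeger set of a regular hexagon. We deduce the analogue of Caffarelli and Lin's conjecture for the Robin Laplacian.
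\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Om\subset\R^2$ be a nonempty bounded open set. An \emph{$N$-cluster} in $\Om$ is a family $\E=\{\E(i)\}_{i=1}^N$ of subsets of $\Om$, called chambers, which have positive area and finite perimeter and are pairwise disjoint up to null sets. In \cite{Car17} Caroccia introduced the \emph{$N$-Cheeger constant}
\begin{equation}\label{HN}
H_N(\Om)=\inf\left\{\sum_{i=1}^N\frac{P(\E(i))}{|\E(i)|}\ \Big|\ \E\text{ is an $N$-cluster in }\Om\right\}
\end{equation}
and described its minimizers, the \emph{Cheeger $N$-clusters}. For $N=1$ one recovers the Cheeger constant $h(\Om)$. The infimum does not change if each ratio is replaced by $h(\E(i))$.

Problem \eqref{HN} is the limit, as $p\to1$, of the optimal partition problem for the first Dirichlet eigenvalue of the $p$-Laplacian. For $p=2$, Caffarelli and Lin \cite{CL07} conjectured that regular hexagons are asymptotically optimal. Let $H$ be the regular hexagon of unit area, so that $h(H)=\sqrt\pi+\sqrt[4]{12}=3.6336\ldots$ (see \cite{KLR06}). Caroccia proved that
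\begin{equation}\label{old}
\frac{2\sqrt\pi}{\sqrt{|\Om|}}\le\liminf_{N\to\infty}\frac{H_N(\Om)}{N^{3/2}}\le\limsup_{N\to\infty}\frac{H_N(\Om)}{N^{3/2}}\le\frac{h(H)}{\sqrt{|\Om|}},
\end{equation}
and conjectured that the limit exists and equals the right-hand side.

Two variants of this conjecture have since been established. Bucur, Fragal\`a, Velichkov and Verzini \cite{BFVV18} proved it under the constraint that the chambers be convex. Bucur and Fragal\`a \cite{BF19} removed convexity, on Lipschitz sets, for the problem in which the sum is replaced by the \emph{largest} Cheeger constant. A lower bound for the largest constant does not control the average. To our knowledge the conjecture for \eqref{HN} has remained open. Our results, stated in full in Section \ref{sec2}, contain the following.

\medskip
\noindent Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}. \emph{For every bounded open set $\Om\subset\R^2$,
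\[
\lim_{N\to\infty}\frac{H_N(\Om)}{N^{3/2}}=\frac{h(H)}{\sqrt{|\Om|}}.
\]
If $\Om$ has Lipschitz boundary then, for a universal $c>0$ and all large $N$,
\[
c\,\frac{P(\Om)}{|\Om|}\,N\le H_N(\Om)-\frac{h(H)}{\sqrt{|\Om|}}N^{3/2}\le 8\,\frac{P(\Om)}{|\Om|}\,N,
\]
and all but $O(\sqrt N)$ chambers of a Cheeger $N$-cluster are, after rescaling, close to the Cheeger set of $H$.}
\medskip

The proof uses several earlier ideas. The structure of optimal clusters comes from \cite{Car17} and \cite{BF19}. From \cite{BF19} we also take the inner parallel curve of a chamber and the plan of estimating the empty region separately. From Hales \cite{Hal01} we take the device of penalizing the number of sides and the truncated areas between sides and chords, together with the use of reflections and of Dido's inequality. Hales' hexagonal inequality itself is not needed. What is new is a pair of local inequalities, one for the chambers and one for the holes between them, which hold when neighboring chambers have different sizes and whose penalty terms cancel in the sum.

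For Dirichlet partitions, Cen \cite{Cen26} has recently estimated the rate of convergence to the limit constant, whose value is not determined there, and has shown that the rate is sharp on particular domains. That work uses an auxiliary energy with a free number of cells, as we do in \eqref{G}. The emergence of almost hexagonal chambers in equal-area clusters of low perimeter is studied by Caroccia, DeMason and Maggi \cite{CDM25}.

Section \ref{sec2} contains the statements. Section \ref{sec3} describes the clusters we work with, and Section \ref{sec4} contains the local inequalities. The theorems are proved in Section \ref{sec5} and applied to Robin eigenvalues in Section \ref{sec6}.

\section{Basic definitions and asymptotic theorems}\label{sec2}

For $q\in\R$ set
\[
M_{N,q}(\Om)=\inf\left\{\Big(\frac1N\sum_{i=1}^N\Big(\frac{P(\E(i))}{|\E(i)|}\Big)^q\Big)^{1/q}\ \Big|\ \E\text{ is an $N$-cluster in }\Om\right\},
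\]
with the geometric mean for $q=0$. For $q=\infty$ use the maximum. Then $M_{N,q}$ is nondecreasing in $q$, and $M_{N,1}=H_N/N$. The value given by $N$ regular hexagons of total area $|\Om|$ is
\[
\s_N=h(H)\sqrt{N/|\Om|}.
\]
The letters $c,C$ denote positive universal constants.

\begin{theorem}\label{thm1}
Let $\Om\subset\R^2$ be a bounded open set and $q\in[-1,\infty]$. Then:
\begin{itemize}
\item[(i)] $M_{N,q}(\Om)/\s_N\to1$ as $N\to\infty$.
\item[(ii)] If congruent copies of $\Om$ tile the plane up to a null set, then $M_{N,q}(\Om)\ge\s_N$ for every $N$. Equality holds when $\Om$ is a row of $N$ cells of a regular honeycomb.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm2}
Let $\Om\subset\R^2$ be a bounded open set with Lipschitz boundary. There is $N_0(\Om)$ such that, for all $N\ge N_0(\Om)$ and $q\in[-1,\infty]$,
\[
c\,\frac{P(\Om)}{|\Om|}\le M_{N,q}(\Om)-\s_N\le8\,\frac{P(\Om)}{|\Om|}.
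\]
\end{theorem}

Call a chamber of a Cheeger $N$-cluster \emph{$\e$-hexagonal} if it has three properties: it is simply connected and compactly contained in $\Om$; it touches the other chambers along exactly six arcs; and, after a dilation by $\sqrt{N/|\Om|}$ and a rigid motion, it lies within Hausdorff distance $\e$ of the Cheeger set of $H$.

\begin{theorem}\label{thm3}
Let $\Om\subset\R^2$ be a bounded open set, let $\e>0$, and let $\E_N$ be a Cheeger $N$-cluster of $\Om$. The number of chambers of $\E_N$ that are not $\e$-hexagonal is $o(N)$. If $\Om$ has Lipschitz boundary, it is at most $C(\Om,\e)\sqrt N$.
\end{theorem}

\begin{remark}
Some lower bound on $q$ is necessary. Choose $k$ disjoint discs in the unit square with total area larger than $4\pi/h(H)^2$, a number less than $1$. The power mean of their Cheeger constants is less than $h(H)\sqrt k$ for $q=-2$, hence also for some $q_0>-2$. Repeating the pattern periodically shows that Theorem \ref{thm1} fails for $q\le q_0$. We do not determine the critical exponent in $(-2,-1]$.
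\end{remark}

\subsection{The role of the deficit}
Put $r(E)=|E|/P(E)$. The isoperimetric inequality gives
\begin{equation}\label{iso}
|E|\ge4\pi r(E)^2.
\end{equation}
We use the constants
\[
\ka=\frac{\sqrt[4]{12}}{\sqrt\pi}=1.05007\ldots,\qquad v=\frac1{\sqrt3}-\frac\pi6=0.05375\ldots,
\]
\begin{equation}\label{S}
S=h(H)^2=2\pi+2\pi\ka+6v=13.2035\ldots
\end{equation}
Taking the supremum over clusters in $\Om$ with any finite number of chambers, possibly zero, define
\begin{equation}\label{G}
G(\Om)=\sup_\E\sum_i\big(2r(\E(i))-1\big),\qquad D(\Om)=|\Om|-S\,G(\Om).
\end{equation}
Let $\bar r$ be the arithmetic mean of the numbers $r(\E(i))$ for an $N$-cluster in $\Om$. Since $|\s_N\Om|=SN$, dilating the cluster gives $SN(2\s_N\bar r-1)\le SN-D(\s_N\Om)$. The inequality $1/x\ge2-x$, applied to $x=\s_N\bar r$, then yields
\begin{equation}\label{reduction}
M_{N,-1}(\Om)\ge\s_N+\frac{D(\s_N\Om)}{2\s_N|\Om|}.
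\end{equation}
All our lower bounds thus reduce to lower bounds on the deficit $D$.

\section{Existence and regularity of efficient clusters}\label{sec3}

We write $E_i=\E(i)$ and $r_i=r(E_i)$.

\begin{definition}
An $N$-cluster $\E$ in $\Om$ is \emph{efficient} if
\begin{itemize}
\item[(a)] no $N$-cluster $\F$ in $\Om$ satisfies $r(\F(i))\ge r_i$ for all $i$, with at least one strict inequality;
\item[(b)] every $E_i$ is indecomposable and $r_i\ge1/3$.
\end{itemize}
\end{definition}

Property (a) implies
\begin{equation}\label{min}
P(F)\ge|F|/r_i\qquad\text{for all }F\subseteq\Om\setminus\textstyle\bigcup_{j\ne i}E_j,
\end{equation}
with equality for $F=E_i$. A set of finite perimeter is a countable disjoint union of indecomposable components, whose perimeters add up to its own \cite{ACMM01}. By \eqref{min}, every component of $E_i$ has ratio $r_i$. We may therefore replace each chamber by one of its components without losing (a).

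It follows that \emph{$G(\Om)$ is attained by an efficient cluster}. Indeed, in a maximizing sequence we may discard the chambers with $r_i<1/2$. The others satisfy $|E_i|\ge\pi$ and $P(E_i)\le2|E_i|$, so their number and perimeters are bounded. Compactness and lower semicontinuity give a maximizer with all $r_i\ge1/2$, and a maximizer satisfies (a).

Call a point of $\pa\Om$ \emph{flat} if $\Om$ coincides with an open half-plane near it. Let $Z$ be the closed set of the remaining points of $\pa\Om$. The next proposition adapts the structure results of \cite{Car17,BF19} to efficient clusters.

\begin{proposition}\label{structure}
Let $\E$ be efficient in $\Om$. Up to null sets the chambers are open, and the following statements hold in $\R^2\setminus Z$.
\begin{itemize}
\item[(i)] Each $\pa E_i$ is a $C^1$ curve. No point lies on three of the sets $\pa E_1,\dots,\pa E_N,\pa\Om$.
\item[(ii)] The components of $\pa E_i\setminus(\pa\Om\cup\bigcup_{j\ne i}\pa E_j)$, called \emph{free arcs}, are circular arcs of radius $r_i$ and opening angle at most $\pi$, convex as seen from $E_i$.
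\item[(iii)] The components of $\pa E_i\cap\pa E_j$ and of $\pa E_i\cap\pa\Om$, called \emph{sides}, are points or curves of constant curvature. This curvature, as seen from $E_i$, is at most $1/r_i$.
\item[(iv)] The free arcs and the sides form a locally finite family. At each end of a side the two boundaries separate tangentially and enclose a cusp of the external chamber $\Om\setminus\bigcup_i\overline{E_i}$. A side reduced to a point has two ends.
\end{itemize}
\end{proposition}

\begin{proof}
Let $F\Delta E_i\cc B$, where $B$ is a small ball centered outside $Z$. Since half-planes locally minimize the perimeter, $P(F\cap\Om)\le P(F)$. For every $F'$ of finite perimeter we have
\[
P(F'\setminus E_j)+P(E_j\setminus F')\le P(F')+P(E_j),
\]
so \eqref{min} gives $P(F'\setminus E_j)\le P(F')+3|F'\cap E_j|$. Remove the chambers $E_j$, $j\ne i$, from $F\cap\Om$ one at a time, and apply \eqref{min} to the resulting set. This gives
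\[
P(E_i)\le P(F)+3|F\Delta E_i|.
\]
A planar set with this property has $C^1$ boundary \cite[Part III]{Mag12}. Three disjoint sets cannot all have density $1/2$ at one point, so (i) follows.

Near a free arc, $E_i$ minimizes $P-|\cdot|/r_i$ without constraint. The first variation gives the curvature $1/r_i$. The second variation gives $\int(\varphi'^2-\varphi^2/r_i^2)\ge0$ for every $\varphi$ compactly supported in the arc, so its length is at most $\pi r_i$. This proves (ii).

Sides on $\pa\Om$ are straight. A variation of a side between $E_i$ and $E_j$ which preserved the areas and shortened the side would contradict (a). Such a side therefore has constant curvature. Inward variations in \eqref{min} bound the curvature by $1/r_i$. This proves (iii).

Near a contact point, write the two sets in contact as $\{y<f(x)\}$ and $\{y>g(x)\}$, where $f\le g$ on an interval $I$. By (ii), $g-f$ is convex on each component of $\{f<g\}$. No such component can then be compactly contained in $I$. Hence $\{f=g\}$ is connected, and (iv) follows.
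\end{proof}

\subsection{Windows}
To stay away from $Z$ we restrict the cluster to a smaller set.

\begin{definition}
A \emph{window} for an efficient cluster is an open set $U\subseteq\Om$ with $\overline U\cap Z=\emptyset$, bounded by finitely many disjoint Jordan curves. These curves consist of finitely many segments of $\pa\Om$ and circular arcs of radius at most $2$, called \emph{cuts}, which lie in $\Om$ except possibly for their endpoints. The cuts must be transversal to each other, to $\pa\Om$ and to every $\pa E_i$. They must contain no end of a side, and no two of them may meet on a $\pa E_i$.

We denote by $J$ the number of segments and cuts, plus the number of points at which the cuts meet $\bigcup_i\pa E_i$.
\end{definition}

A \emph{hole} is a component of $U\setminus\bigcup_i\overline{E_i}$. A \emph{wall} is a component of $(\pa U\cap\pa\Om)\setminus\bigcup_i\pa E_i$. A hole, or a chamber meeting $U$, is \emph{whole} if its closure misses the cuts, and \emph{truncated} otherwise.

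If the closure of a component of $E_i\cap U$ misses the cuts, then by indecomposability this component is all of $E_i$. Hence the truncated holes, and the components in $U$ of the truncated chambers, number at most $CJ$.

Let $n_i$ be the number of free arcs of $E_i$ in $U$, where the pieces of an arc divided by the cuts are counted separately. Let $\chi_i$ be the Euler characteristic of $E_i\cap U$. For a hole $Q$, let $m(Q)$ and $b(Q)$ be the numbers of free arcs and of walls bounding it, and let $\chi(Q)\le1$ be its Euler characteristic.

\begin{lemma}\label{euler}
We have $\ \sum_i(n_i-6\chi_i)+\sum_Q\big(2m(Q)+3b(Q)-6\chi(Q)\big)\le CJ$.
\end{lemma}

\begin{proof}
Add the Gauss--Bonnet formulas for the holes and the sets $E_i\cap U$, and subtract the one for $U$. The curvature integrals cancel. Each cusp contributes $\pi$, there are at most $CJ$ other corners, and $|\chi(U)|\le J$. So $2\sum\chi_i+2\sum\chi(Q)$ equals the number of cusps, up to an error $CJ$.

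Each cusp accounts for two ends of free arcs or walls, and at most $CJ$ ends lie on the cuts. Hence there are $\sum_Q(m+b)$ cusps, again up to $CJ$. Since $\sum_in_i=\sum_Qm$, the claim follows.
\end{proof}

\section{The local inequalities}\label{sec4}

Fix an efficient cluster $\E$ and a window $U$.

\subsection{Technical tools}
We shall often use the identity
\begin{equation}\label{quad}
\min_{r\in\R}\big[a(r-1)^2+dr^2\big]=\frac{ad}{a+d}\qquad(a+d>0).
\end{equation}
Let $w(r)$ be the truncation of $v(3-2/r)$ to the interval $[-0.06,0.06]$. For $r\ge1/3$,
\begin{equation}\label{w}
vr^2-\tfrac8{15}(r-1)^2\le w(r)\le vr^2,\qquad 0<w(r)+\tfrac1{12}<0.1434.
\end{equation}
Indeed, $vr^2-v(3-2/r)=v(1+2/r)(r-1)^2$ lies between $0$ and $7v(r-1)^2$, while $vr^2-\frac8{15}(r-1)^2<0.06$ by \eqref{quad}.

To each side $e$ of each chamber we attach a number $t_e$. Suppose that $e\subset U$ is an arc of radius $R$ and angle $\theta\in(0,2\pi]$, shared by $E_i$ and $E_j$ and convex as seen from $E_i$. Then $R\ge r_i$. Put
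\[
t=\min\Big\{\tfrac12(R-r_i)^2(\theta-\sin\theta),\ 0.9\Big\}\quad\text{if }\theta<2\pi,\qquad t=1.2\quad\text{if }\theta=2\pi.
\]
Set $t_e=t$ for $E_i$ and $t_e=-t$ for $E_j$. For all other sides set $t_e=0$. We claim that
\begin{equation}\label{length}
\HH^1(e)\ge3.2\,|t_e|.
\end{equation}
If $\theta<2\pi$, let $\ell=(R-r_i)\theta$. Then $t\le\ell^2\theta/12$ and
\[
R\theta\ge\frac\ell2+\frac\ell2+\frac\theta3\ge3\Big(\frac{\ell^2\theta}{12}\Big)^{1/3}\ge3t^{1/3}\ge3.2\,t.
\]
If $\theta=2\pi$, the circle encloses $E_i$, so by \eqref{iso} its length is at least $4\pi/3>3.2\cdot1.2$.

For a chamber meeting $U$ and for a hole we define
\begin{align}
\Phi_i&=|E_i|-S(2r_i-1)+\ka\sum_{e\text{ side of }E_i}t_e+n_iw(r_i)+\frac{n_i-6\chi_i}{12},\label{Phi}\\
\Psi(Q)&=|Q|-\sum_{k=1}^{m(Q)}w(\rho_k)+\frac{2m(Q)+3b(Q)-6\chi(Q)}{12},\label{Psi}
\end{align}
where $\rho_1,\dots,\rho_{m(Q)}$ are the radii of the free arcs bounding $Q$. Both quantities vanish on the honeycomb of rounded hexagons with $r_i=1$.

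There are two immediate estimates. By \eqref{length}, $\ka\sum|t_e|\le0.985|E_i|$. Together with \eqref{iso}, \eqref{w} and $P(E_i)\le3|E_i|$, this gives
\begin{equation}\label{crudePhi}
\Phi_i\ge cP(E_i)-C-\chi_i/2.
\end{equation}
Since $w\le0.06$, we also have
\begin{equation}\label{crudePsi}
\Psi(Q)\ge|Q|+\frac{m(Q)}{10}+\frac{b(Q)}4-\frac{\chi(Q)}2.
\end{equation}

\subsection{The holes}
Let $A(\rho_1,\rho_2,\rho_3)$ be the area of the gap between three mutually externally tangent discs with the given radii. One radius may be infinite. The function $A$ is homogeneous of degree two. It is also increasing in each variable: if two discs are kept fixed and the third grows, the gap grows as a set. To see this, invert at the common point of the fixed discs. They become half-planes, and the third disc slides along the strip between them.

\begin{lemma}\label{triangle}
If $\rho_1,\rho_2,\rho_3\in[1/3,\infty)$, then $A(\rho_1,\rho_2,\rho_3)\ge w(\rho_1)+w(\rho_2)+w(\rho_3)$.
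\end{lemma}

\begin{proof}
Let $2\beta_k$ be the angles of the triangle of the centers. Its incircle touches its sides at the contact points of the discs, so
\[
A=\sum_k\rho_k^2\,g(\beta_k),\qquad g(\beta)=\tan\beta-\beta.
\]
With $\tau=\tan\beta$ we have $g'=\tau^2$, $g''=2\tau(1+\tau^2)$ and $g=\int_0^\tau\frac{s^2}{1+s^2}\,ds\ge\frac{\tau^3}{3(1+\tau^2)}$. Thus $3gg''\ge2g'^2$, which says that $g^{1/3}$ is convex. By the inequalities of H\"older and Jensen,
\[
A\Big(\sum_k\frac1{\rho_k}\Big)^2\ge\Big(\sum_kg(\beta_k)^{1/3}\Big)^3\ge27g(\pi/6)=27v.
\]
With $u=\frac13\sum1/\rho_k$ we obtain $A\ge3v/u^2\ge3v(3-2u)=\sum_kv(3-2/\rho_k)$. This proves the lemma unless some $w(\rho_k)$ equals $-0.06$.

Suppose that $w(\rho_1)=-0.06$ and put $s=\min\{\rho_2,\rho_3,1\}$. Then $\sum w(\rho_k)\le\min\{w(\rho_2),w(\rho_3)\}\le0.06s^2$, whereas
\[
A\ge s^2A(\tfrac13,1,1)=s^2\Big(\frac{\sqrt7}3-\frac89\arccos\frac34-\frac\pi{18}\Big)>0.064\,s^2.\qedhere
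\]
\end{proof}

\begin{proposition}\label{holes}
If $Q$ is a whole hole, then $\Psi(Q)\ge0$. If in addition $b(Q)\ge1$, then $\Psi(Q)\ge1/20$.
\end{proposition}

\begin{proof}
Write $m=m(Q)\ge1$ and $b=b(Q)$. By \eqref{crudePsi} we may assume that $\chi(Q)=1$ and $b\le1$. Let $\alpha_k\in(0,\pi]$ be the opening angles of the free arcs. Since $Q$ has $m+b$ cusps, the Gauss--Bonnet formula gives
\begin{equation}\label{angles}
\sum_k\alpha_k=(m+b-2)\pi.
\end{equation}
In particular $m+b\ge3$.

\emph{Step one: $b=1$.} If $m\ge3$, then \eqref{crudePsi} suffices. If $m=2$, then
\[
|Q|=A(\rho_1,\rho_2,\infty)\ge A(\rho_1,\rho_2,1)\ge w(\rho_1)+w(\rho_2),
\]
so $\Psi(Q)\ge1/12$.

\emph{Step two: $b=0$.} The case $m=3$ is Lemma \ref{triangle}. Let $m\ge4$, and let $B_k$ be the open disc, with center $o_k$, whose boundary contains the $k$-th arc. Consecutive discs are externally tangent. The closed polygon $o_1\dots o_m$ turns by $\pi-\alpha_k\in[0,\pi)$ at $o_k$, and by \eqref{angles} its total turning is $2\pi$. Hence it bounds a convex polygon $\Pi$.

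Let $\Sigma_k\subset B_k$ be the sector spanned by the $k$-th arc. Comparing winding numbers gives $1_\Pi=1_Q+\sum_k1_{\Sigma_k}$ almost everywhere. By convexity, $\Pi\cap B_k\subseteq\overline{\Sigma_k}$. If two discs overlapped, they would overlap on the segment joining their centers, and hence on a subset of $\Pi$ of positive area. This is impossible, so the discs are pairwise disjoint.

Take a largest disc in $Q$, with center $o$ and radius $d$. It cannot touch a cusp, so it is externally tangent to $B_k$ whenever it touches the $k$-th arc. It touches at least three arcs. Otherwise we could enlarge it after moving $o$ in a direction having nonnegative scalar product with the at most two corresponding vectors $o-o_k$. Hence two contact points are seen from $o$ at an angle at most $2\pi/3$.

Let $s=\min_k\rho_k$. The two discs of radius $s$ that are internally tangent to the respective $B_k$ at these points are disjoint. Therefore $2s\le\sqrt3(s+d)$, and
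\[
|Q|\ge\pi(2/\sqrt3-1)^2s^2\ge0.075\,s^2.
\]
By the inequality of arithmetic and geometric means,
\[
0.075s^2-v(3-2/s)\ge3(0.075v^2)^{1/3}-3v>0.018.
\]
Thus $|Q|-w(s)\ge0.018$, an inequality which is trivial if $w(s)=-0.06$. We conclude that
\[
\Psi(Q)\ge0.018-0.06(m-1)+\frac{m-3}6>0.\qedhere
\]
\end{proof}

\subsection{The chambers}
The curves below may intersect themselves, and areas are signed. We use three classical inequalities (see \cite{Bla16}).
\begin{itemize}
\item A closed curve of area $a$ has length at least $2\sqrt{\pi|a|}$.
\item A path enclosing an area $a$ with its chord has length at least $\sqrt{2\pi|a|}$. This is Dido's inequality, which follows from the previous one by reflection.
\item A closed polygon of area $a$ with at most $n$ vertices, $n\ge3$, has length at least $2\ka_n\sqrt{\pi|a|}$, where $\ka_n^2=\frac n\pi\tan\frac\pi n$. For $a\ne0$, equality holds only for the regular $n$-gon.
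\end{itemize}
The numbers $\ka_n$ decrease to $1$, we have $\ka_6=\ka$, and
\[
\ka_3=1.2860\ldots,\quad\ka_4=1.1283\ldots,\quad\ka_5=1.0753\ldots,\quad\ka_7=1.0358\ldots,\quad\ka_8=1.0270\ldots
\]

\begin{lemma}\label{curve}
Let $\Gamma$ be a closed curve of length $L$ and area at least $\pi$, made of $n\ge2$ circular arcs or segments, possibly reduced to points. Let $x_e$ be the signed area between the arc $e$ and its chord. Suppose that $z\ge-6$ and $\sum x_e\le z\le\sum|x_e|$. Then $\Delta=L+\ka z-2\pi\ka$ satisfies
\[
\Delta\ge0.145\,(6-n)\quad\text{if }n\le6,\qquad\Delta\ge-0.12\min\{n-6,3\}\quad\text{if }n\ge7.
\]
If $n=6$ and $\Delta\to0$ along a sequence of such curves, then, up to rigid motions, the six arcs converge in $C^1$ to the sides of a regular hexagon of area $\pi$.
\end{lemma}

\begin{proof}
Let $\ell_e$ and $c_e$ be the lengths of $e$ and of its chord, and let $L_0=\sum c_e$. The polygon of the chords has area at least $\pi-z$. Reflecting the arcs with $x_e<0$ in their chords gives
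\begin{equation}\label{reflect}
L\ge2\sqrt{\pi\big(\pi+2\textstyle\sum x_e^-\big)},\qquad x^-=\max\{-x,0\}.
\end{equation}
The function $\psi(y)=2\sqrt{\pi(\pi+2y)}-\ka y-2\pi\ka$ is concave, and
\begin{equation}\label{psi}
\psi(0)>-0.315,\quad\psi(0.6)>0.15,\quad\psi(1)>0.39,\quad\psi(2)>0.77,\quad\psi(6)>0.89.
\end{equation}
By \eqref{reflect}, $\Delta\ge\psi(-z)$ if $z\le0$, and $\Delta\ge\ka z-0.315$ if $z\ge0$.

\emph{Step one: $n\le4$.} For $z\le\pi$ and $k=\max\{n,3\}$, the polygonal inequality gives
\[
\Delta\ge f_k(z):=2\ka_k\sqrt{\pi(\pi-z)}+\ka z-2\pi\ka,
\]
and $f_k$ is concave. If $n\le3$ and $\Delta<0.58$, then $-2<z<1$. This is impossible, because $f_3(-2)$ and $f_3(1)$ exceed $1$. If $n=4$ and $\Delta<0.29$, then $-1<z<0.6$. This is impossible too, because $f_4(-1)$ and $f_4(0.6)$ exceed $0.4$.

\emph{Step two: $n\ge5$.} We may assume that $\Delta<0.145$. Then $-0.6<z<0.44$ and $L<6.743-\ka z<7.38$. Dido's inequality, applied to the polygon with one chord removed, gives $L-\ell_e\ge L_0-c_e\ge\sqrt{2\pi(\pi-z)}$. Hence
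\[
\ell_e\le6.743-\ka z-\sqrt{2\pi(\pi-z)}\le2.53,
\]
where by convexity it suffices to check $z=-0.6$ and $z=0.44$. It follows that $\sum\ell_e^3\le2.53^2L<48$.

Parametrize $e$ by arc length as $(\xi,\eta)$, with its chord on the $\xi$-axis and $\int\xi'=c_e$. Since $\eta'^2\le2(1-\xi')$,
\[
|x_e|\le\int_0^{\ell_e}|\eta|\,ds\le\int_0^{\ell_e}\Big|s-\frac{\ell_e}2\Big|\,|\eta'|\,ds\le\Big(\frac{\ell_e^3(\ell_e-c_e)}6\Big)^{1/2}.
\]
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{z}
z^2\le8(L-L_0).
\end{equation}
Moreover,
\[
2\sqrt{\pi(\pi-z)}=2\pi-z-\frac{z^2}{(\sqrt\pi+\sqrt{\pi-z})^2}\ge2\pi-z-\frac{z^2}{11}.
\]
Put $\delta=L_0-2\ka_n\sqrt{\pi(\pi-z)}\ge0$. Since $8\ka_n/11<4/5$, we find
\begin{equation}\label{stab}
\Delta\ge\tfrac15(L-L_0)+\delta+(\ka_n-\ka)(2\pi-z).
\end{equation}
Here $5.84<2\pi-z<6.89$. The last term of \eqref{stab} thus exceeds $0.145$ for $n=5$ and vanishes for $n=6$. It exceeds $-0.12$, $-0.24$ and $-0.36$ for $n=7$, $n=8$ and $n\ge9$ respectively.

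Finally, let $n=6$ and $\Delta\to0$. By \eqref{stab} and \eqref{z}, $L-L_0\to0$, $z\to0$ and $L_0\to2\pi\ka$. Any limit of the polygons of chords has area at least $\pi$ and length $2\pi\ka$, so it is a regular hexagon of area $\pi$. Since $\ell_e-c_e\to0$, the opening angles of the arcs tend to zero.
\end{proof}

Let $E_*$ be the $1$-neighborhood of a regular hexagon of area $\pi$. By \cite{KLR06}, it is the Cheeger set of a regular hexagon of area $S$.

\begin{proposition}\label{chambers}
If $E_i$ is a whole chamber, then $\Phi_i\ge0$. Moreover, for each $\e>0$ there is $\delta(\e)>0$ with the following property. If $\Phi_i<\delta(\e)$, then $r_i\ge3/4$, and $E_i$ is simply connected, has exactly six sides, all of positive length, and lies within Hausdorff distance $\e$ of a congruent copy of $E_*$.
\end{proposition}

\begin{proof}
Write $r=r_i$. The boundary of $E_i$ consists of an outer Jordan curve $\gamma$ and of $1-\chi_i$ inner curves. Since $|E_i|=rP(E_i)$, we can split $\Phi_i$ among these curves. By \eqref{w}, \eqref{length} and $3.2r>\ka$, each inner curve contributes at least $1/2$. It remains to study
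\[
F=r\HH^1(\gamma)-S(2r-1)+\ka T+n\big(w(r)+\tfrac1{12}\big)-\tfrac12,
\]
where $n$ is the number of free arcs on $\gamma$ and $T=\sum_{e\subset\gamma}t_e$.

If $n=0$, then $\gamma$ is a circle shared with another chamber, and $T=1.2$. By \eqref{iso},
\[
F\ge4\pi r^2-S(2r-1)+0.76\ge S-\frac{S^2}{4\pi}+0.76>0.09.
\]
The case $n=1$ does not occur. The only side would join the two ends of the free arc tangentially, so $\gamma$ would be a circle of radius $r$, contrary to \eqref{iso}.

Let $n\ge2$. Following \cite{BF19}, consider the inner parallel curve $\Gamma=\gamma-r\nu$, where $\nu$ is the outer normal. The free arcs collapse to points, and $\Gamma$ consists of $n$ arcs, one for each side. The curvature of $\gamma$ is at most $1/r$, so Steiner's formulas give
\[
L:=\operatorname{length}(\Gamma)=\HH^1(\gamma)-2\pi r,\qquad\operatorname{area}(\Gamma)=\operatorname{area}(\gamma)-r\HH^1(\gamma)+\pi r^2\ge\pi r^2.
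\]
Let $x_e$ be the signed area between the arc of $\Gamma$ parallel to $e$ and its chord. On a convex or straight side, $t_e=\min\{x_e,0.9\}\ge0$. On a concave side, $x_e=-\frac12(R+r)^2(\theta-\sin\theta)\le t_e\le0$. Put
\[
Y=\sum_{e\subset\gamma}t_e^-,\qquad\Delta=\frac Lr+\frac{\ka T}{r^2}-2\pi\ka.
\]
By \eqref{S} and \eqref{w},
\begin{equation}\label{F}
\begin{split}
F&=S(r-1)^2+6\big(w(r)-vr^2\big)+r^2\Delta+(n-6)\big(w(r)+\tfrac1{12}\big)\\
&\ge10(r-1)^2+r^2\Delta+(n-6)\big(w(r)+\tfrac1{12}\big).
\end{split}
\end{equation}

\emph{Case one: $Y\ge6r^2$.} A concave side is shorter than its parallel arc, so $L\ge3.2Y$ by \eqref{length}. From the definition of $F$,
\[
F\ge2\pi r^2+6r^2(3.2r-\ka)-S(2r-1)-\tfrac12\ge19r^3-26.5r+12.7>0.6.
\]

\emph{Case two: $Y<6r^2$ and some $x_e>0.9$.} Then $T\ge0.9-Y$. By \eqref{reflect}, applied to $\Gamma/r$, and \eqref{psi},
\[
r^2\Delta\ge0.9\ka+r^2\psi(Y/r^2)\ge0.945-0.315r^2.
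\]
Hence \eqref{F} and \eqref{quad} give $F\ge0.945-0.326-4\cdot0.1434>0.04$.

\emph{Case three: $Y<6r^2$ and all $x_e\le0.9$.} Then $x_e\le t_e\le|x_e|$ for every $e$, and Lemma \ref{curve} applies to $\Gamma/r$ with $z=T/r^2$. We combine it with \eqref{F}, \eqref{w} and \eqref{quad}. If $j=6-n\in\{1,2,3,4\}$, then
\[
F\ge10(r-1)^2+0.091jr^2-\frac j{12}\ge j\Big(\frac{0.91}{10.364}-\frac1{12}\Big)>0.004.
\]
If $n\ge7$ and $j=\min\{n-6,3\}$, then
\[
F\ge j\Big(2.8(r-1)^2-0.067r^2+\frac1{12}\Big)>0.01.
\]
If $n=6$, then $F\ge10(r-1)^2+r^2\Delta\ge0$.

This proves that $\Phi_i\ge0$. Along any sequence of chambers with $\Phi_i\to0$, there are eventually no inner curves and we are in Case three with $n=6$. Moreover $r\to1$ and $\Delta\to0$. By Lemma \ref{curve}, the arcs of $\Gamma$ converge in $C^1$ to the sides of a regular hexagon of area $\pi$. Hence $\gamma$ converges uniformly to $\pa E_*$, up to rigid motions.
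\end{proof}

\subsection{Summing the inequalities}

\begin{proposition}\label{balance}
There is a universal constant $C_0$ such that the quantity
\[
\mathcal R=|\Om|-S\sum_i(2r_i-1)+|\Om\setminus U|+C_0J
\]
has the following properties:
\begin{itemize}
\item[(i)] $0\le\sum_{E_i\text{ whole}}\Phi_i\le\mathcal R$;
\item[(ii)] there is a set $V\subseteq U$ with $P(V)+|U\setminus V|\le C\mathcal R$.
\end{itemize}
\end{proposition}

\begin{proof}
Sum \eqref{Phi} over the chambers meeting $U$ and \eqref{Psi} over the holes. The terms $t_e$ cancel in pairs, and so do the terms containing $w$. The last terms are controlled by Lemma \ref{euler}. A chamber disjoint from $U$ satisfies $S(2r_i-1)\le Sr_i^2\le2|E_i|$ by \eqref{iso}. Since $\sum_i|E_i|+\sum_Q|Q|\le|\Om|$, we obtain
\[
\sum\Phi_i+\sum\Psi(Q)\le|\Om|-S\sum_i(2r_i-1)+|\Om\setminus U|+CJ.
\]
We estimate the truncated chambers and holes by \eqref{crudePhi} and \eqref{crudePsi}. For $C_0$ large enough this gives
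\[
J+\sum_{\text{whole}}\Phi_i+\sum_{\text{whole}}\Psi(Q)+c\sum_{\text{truncated}}P(E_i)+\sum_{\text{truncated}}\Big(|Q|+\frac{m(Q)}{10}\Big)\le\mathcal R.
\]
All the terms on the left are nonnegative by Propositions \ref{holes} and \ref{chambers}. This proves (i).

Let $\mathcal B$ be the family of holes that are truncated or have a wall. For a whole hole in $\mathcal B$, \eqref{crudePsi} and Proposition \ref{holes} give $|Q|+m(Q)/10\le\Psi(Q)+1/2\le11\Psi(Q)$. Hence
\[
\sum_{Q\in\mathcal B}\big(|Q|+m(Q)\big)\le C\mathcal R.
\]
Let $I$ index the chambers that are truncated or have a free arc on a hole of $\mathcal B$. Then $\#I\le C\mathcal R$, and \eqref{crudePhi} yields $\sum_{i\in I}P(E_i)\le C\mathcal R$.

Set $V=U\setminus\bigcup_{Q\in\mathcal B}Q$. A whole chamber with a side on $\pa\Om$ belongs to $I$, because a wall starts at each end of that side. Therefore $\pa V$ is contained in the union of the cuts and of the sets $\overline U\cap\pa E_i$, $i\in I$. The cuts have total length at most $4\pi J$, and (ii) follows.
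\end{proof}

\section{The asymptotic behavior of $H_N$}\label{sec5}

\subsection{Technical lemmas}

\begin{lemma}\label{windows}
\begin{itemize}
\item[(i)] Let $\Om$ be bounded and open. There is a function $\omega(\s)=o(\s^2)$, as $\s\to\infty$, such that every efficient cluster in $\s\Om$ has a window with $J+|\s\Om\setminus U|\le\omega(\s)$. If $\Om$ is Lipschitz, one can take $\omega(\s)=O(\s)$.
\item[(ii)] Let $\Pi$ be a bounded open set bounded by disjoint simple polygons, with $k$ vertices in total. Every efficient cluster in $\Pi$ has a window with $J+|\Pi\setminus U|\le Ck$.
\end{itemize}
\end{lemma}

\begin{proof}
Test \eqref{min} with $E_i\setminus B_\rho(x)$. For almost every $\rho$ this gives
\[
P(E_i;B_\rho(x))\le3|E_i\cap B_\rho(x)|+\HH^1(E_i\cap\pa B_\rho(x)).
\]
Hence $\sum_iP(E_i;B_\rho(x))\le3\pi\rho^2+2\pi\rho$ for all $\rho$. Let $\eta\le1$. By the coarea inequality, for a set of radii $\rho\in(\eta,2\eta)$ of positive measure the circle $\pa B_\rho(x)$ meets $\bigcup_i\pa E_i\setminus Z$ in at most $16\pi$ points. We only use such circles. When finitely many of them are chosen one after another, the transversality and incidence conditions on cuts exclude only countably many radii at each step.

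For (ii), remove from $\Pi$ one such closed disc around each vertex, with $\eta$ small.

For (i), let $\Om'\subseteq\Om$ be a Lipschitz open set, and let $\{x_j\}$ be a maximal $1$-separated subset of $\s\pa\Om'$. It has $O(\s)$ points. Take $\eta=1$ and $U=\s\Om'\setminus\bigcup_j\overline{B_{\rho_j}(x_j)}$. The open discs cover $\s\pa\Om'$, and each meets a bounded number of the others. Thus $U\cc\s\Om$ is a window, and
\[
J+|\s\Om\setminus U|\le\s^2|\Om\setminus\Om'|+C(\Om')\s.
\]
If $\Om$ is Lipschitz we take $\Om'=\Om$. In general $|\Om\setminus\Om'|$ can be made arbitrarily small.
\end{proof}

\begin{lemma}\label{polygon}
Let $\Om$ be a bounded Lipschitz open set. For small $\delta>0$ there is a set $\Pi_\delta\supset\Om$ as in Lemma \ref{windows}(ii), with at most $C(\Om)/\delta$ vertices and with $|\Pi_\delta\setminus\Om|=o(\delta)$.
\end{lemma}

\begin{proof}
Divide $\pa\Om$ into arcs of lengths $\ell_j\in[\delta,2\delta]$, with chords of lengths $c_j$. By rectifiability, $\sum(\ell_j-c_j)\to0$ as $\delta\to0$. The $j$-th arc lies inside the ellipse with foci at its ends and major axis $\ell_j$, hence in a closed rectangle with sides $\ell_j$ and $(\ell_j^2-c_j^2)^{1/2}$. By the Cauchy--Schwarz inequality, these rectangles have total area at most
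\[
2\delta\Big(2P(\Om)\sum_j(\ell_j-c_j)\Big)^{1/2}=o(\delta).
\]
Enlarge them slightly to open rectangles $R_j$ in general position, and put $\Pi_\delta=\Om\cup\bigcup_jR_j$. Since $\HH^1(\pa\Om\cap B_{8\delta}(x))\le C(\Om)\delta$ for every $x$, each $R_j$ meets at most $C(\Om)$ others. This bounds the number of vertices.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}
\emph{Step one: the upper bounds.} As in \cite{Car17}, we use a honeycomb with cells of area $a$. Each cell contains a set with $P/|\cdot|=h(H)/\sqrt a$. Up to a null set, the cells contained in $\Om$ cover the points of $\Om$ at distance more than $1.25\sqrt a$ from $\pa\Om$. If $a=(1-\e)|\Om|/N$ and $N$ is large, there are at least $N$ such cells. Hence $\limsup M_{N,\infty}(\Om)/\s_N\le1$.

If $\Om$ is Lipschitz, the Minkowski content of $\pa\Om$ equals $P(\Om)$ \cite[3.2.39]{Fed69}. The $t$-neighborhood of $\pa\Om$ therefore has area at most $3tP(\Om)$ for small $t$, and we may take
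\[
a=\frac{|\Om|}N\Big(1-\frac{4P(\Om)}{\sqrt{N|\Om|}}\Big).
\]
This gives $M_{N,\infty}(\Om)\le\s_N+(2h(H)+o(1))P(\Om)/|\Om|$, and $2h(H)<8$.

\emph{Step two: arbitrary open sets.} Apply Proposition \ref{balance}(i) to an efficient maximizer for $G(\s\Om)$, with the window of Lemma \ref{windows}(i). We obtain
\begin{equation}\label{Dlow}
D(\s\Om)\ge-C\omega(\s)=o(\s^2).
\end{equation}
Together with \eqref{reduction}, Step one and the monotonicity in $q$, this proves Theorem \ref{thm1}(i).

\emph{Step three: Lipschitz sets.} Fix $K>0$, put $\delta=K/\s$, and take $\Pi_\delta$ from Lemma \ref{polygon}. Since $G$ is monotone under inclusion,
\[
D(\s\Pi_\delta)\le D(\s\Om)+\s^2|\Pi_\delta\setminus\Om|=D(\s\Om)+o(\s).
\]
Apply Proposition \ref{balance}(ii) to an efficient maximizer for $G(\s\Pi_\delta)$, with the window of Lemma \ref{windows}(ii), and scale back by $1/\s$. We find sets $V_\s\subseteq\Pi_\delta$ such that
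\[
P(V_\s)+\s|\Pi_\delta\setminus V_\s|\le C\,\frac{D(\s\Om)}\s+\frac{C(\Om)}K+o(1).
\]
Along any sequence $\s\to\infty$ on which $D(\s\Om)/\s$ is bounded above, $V_\s\to\Om$ in $L^1$. By the lower semicontinuity of the perimeter, and then letting $K\to\infty$, we conclude that
\begin{equation}\label{Dpos}
\liminf_{\s\to\infty}\frac{D(\s\Om)}\s\ge\frac{P(\Om)}C.
\end{equation}
Together with \eqref{reduction} and Step one, this proves Theorem \ref{thm2}.

\emph{Step four: tiles.} Suppose that $\Om$ tiles the plane. A square $W$ of large side $\s$ contains $\s^2/|\Om|-O(\s)$ disjoint copies of $\Om$, and $S\,G(W)\le\s^2$ by \eqref{Dpos}. Placing a maximizer for $G(\Om)$ in each copy and letting $\s\to\infty$, we get $D(\Om)\ge0$. The same holds for $\s_N\Om$, so \eqref{reduction} gives $M_{N,-1}(\Om)\ge\s_N$. A row of $N$ hexagons tiles the plane, and the Cheeger sets of its cells attain the value $\s_N$. This proves Theorem \ref{thm1}(ii).
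\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

\begin{proof}
We first claim that $r_j\le3r_i$ for any two distinct chambers of $\E_N$. Divide $E_j$ by a line into two parts of equal area. Each part has perimeter at most $P(E_j)$. Using the two parts in place of $E_i$ and $E_j$, minimality gives $1/r_i+1/r_j\le4/r_j$, which is the claim.

Dilate the cluster by the factor $\s$ that makes the arithmetic mean of the $r_i$ equal to $1$. By the claim, all the new ratios are at least $1/3$. Moreover $M_{N,-1}(\Om)\le\s\le M_{N,1}(\Om)$. By Theorems \ref{thm1} and \ref{thm2}, $\s/\s_N\to1$, and
\[
e_N:=\big|\s^2|\Om|-SN\big|+\omega(\s)
\]
is $o(N)$ in general and $O(\sqrt N)$ if $\Om$ is Lipschitz.

Replace each chamber by one of its indecomposable components. The resulting cluster is efficient in $\s\Om$ and satisfies $\sum(2r_i-1)=N$. With the window $U\cc\s\Om$ of Lemma \ref{windows}(i), we have $\mathcal R\le Ce_N$. At most $CJ\le Ce_N$ chambers are truncated. By \eqref{iso}, at most $C|\s\Om\setminus U|\le Ce_N$ chambers miss $U$. By Proposition \ref{balance}(i), at most $Ce_N/\delta(\e)$ whole chambers have $\Phi_i\ge\delta(\e)$. All the others satisfy the conclusions of Proposition \ref{chambers}.

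It remains to count the indices with $r_i\ge3/4$ whose original chamber was decomposable. Suppose there are $k$ of them. Adding a second component of each as a new chamber gives $G(\s\Om)\ge N+k/2$. By \eqref{Dlow}, $k\le Ce_N$.

Thus all but $C(\e)e_N$ of the original chambers, dilated by $\s$, satisfy the conclusions of Proposition \ref{chambers}. Since $\s/\s_N\to1$ and $E_*/h(H)$ is congruent to the Cheeger set of $H$, these chambers are $\e$-hexagonal for large $N$.
\end{proof}

\section{Optimal partitions for the Robin Laplacian}\label{sec6}

For $\beta>0$ and a bounded Lipschitz open set $E$, let
\[
\lambda_1(E;\beta)=\inf\left\{\int_E|\nabla u|^2\,dx+\beta\int_{\pa E}u^2\,d\HH^1\ \Big|\ u\in W^{1,2}(E),\ \|u\|_{L^2}=1\right\}.
\]
Let $\Lambda_N(\Om;\beta)$ be the infimum of $\sum_{i=1}^N\lambda_1(E_i;\beta)$ over disjoint nonempty Lipschitz open sets $E_i\subseteq\Om$. The link between this problem and Cheeger partitions is due to Bucur and Fragal\`a. They obtained the honeycomb asymptotics for convex cells in \cite{BF17}, and for the largest eigenvalue in \cite{BF19}. We can now treat the sum without convexity.

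\begin{corollary}
For every bounded open set $\Om\subset\R^2$ and every $\beta>0$,
\[
\Lambda_N(\Om;\beta)=\frac{\beta\,h(H)}{\sqrt{|\Om|}}N^{3/2}+o(N^{3/2}).
\]
If $\Om$ has Lipschitz boundary, the remainder is $O(N)$.
\end{corollary}

\begin{proof}
Let $\|u\|_{L^2(E)}=1$. The coarea formula for $u^2$, extended by zero, gives
\[
h(E)\le\int_E2|u||\nabla u|+\int_{\pa E}u^2\le\frac1\beta\Big(\int_E|\nabla u|^2+\beta\int_{\pa E}u^2\Big)+\beta.
\]
Hence $\Lambda_N(\Om;\beta)\ge\beta H_N(\Om)-\beta^2N$, and the lower bound follows from Theorems \ref{thm1} and \ref{thm2}. A constant test function gives $\lambda_1(E;\beta)\le\beta P(E)/|E|$. Applying this to the rounded hexagons used in the proof of those theorems gives the upper bound.
\end{proof}

This argument does not reach the Dirichlet problem, and we make no claim about the original conjecture of Caffarelli and Lin.

\end{document}
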